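\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,enumerate,esint}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\DIV}{div}
\newcommand{\rn}{{\mathbb{R}^n}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cW}{{\mathcal{W}}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title[Nonlinear Potential Theory at the Poles]{Nonlinear Potential Theory at the Poles:\\ A Fatou--Na\"im--Doob Theorem, Thin Sets, and Domination}
\author{Claude}
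\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the nonlinear counterpart of Doob's theorem on fine limits of quotients of superharmonic functions. If $u$ and $v$ are $p$-superharmonic with Riesz measures $\mu$ and $\nu$, then at $\nu$-almost every pole of $v$ the quotient $u/v$ tends to $(\mathrm d\mu/\mathrm d\nu)^{1/(p-1)}$, outside a set that satisfies a Wiener-type condition. The measures are arbitrary. The operator may have measurable coefficients and Orlicz growth, and needs to be homogeneous only asymptotically.

The exponent in the Wiener-type condition is $\max\{1,1/(p-1)\}$, and we show that it is optimal for all $1<p<n$. In this range, Doob's theorem therefore holds in the fine topology of the $p$-Laplacian exactly when $p\le2$. As applications, we obtain a superposition law for singularities and a domination principle for measures that charge polar sets.
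\end{abstract}

\maketitle

\section{Introduction}

\subsection{Objectives}
The superharmonic functions of nonlinear potential theory are the solutions to
\begin{equation}\label{eq:main}
-\DIV\cA(x,\nabla u)=\mu\quad\text{in }\Omega\subset\rn
\end{equation}
with a nonnegative Radon measure $\mu$, the Riesz measure of $u$. The part of $\mu$ that is singular with respect to capacity sits on the \emph{poles} of $u$, that is, on $\{u=\infty\}$. How does the singularity of $u$ at a pole depend on $\mu$? Wolff potential estimates answer this up to multiplicative constants. For the Laplacian there is an exact answer, the interior form of the Fatou--Na\"im--Doob theorem \cite[1.XI.4]{Doob}: if $u,v$ are positive superharmonic functions with Riesz measures $\mu,\nu$, then
\begin{equation}\label{eq:doob}
\operatorname*{fine\,lim}_{y\to x}\frac{u(y)}{v(y)}=\frac{\mathrm d\mu}{\mathrm d\nu}(x)\quad\text{for $\nu$-a.e.\ pole $x$ of $v$.}
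\end{equation}
The classical proofs rest on the integral representation and the additivity of potentials, or on martingale convergence.

In this paper we establish the analogue of \eqref{eq:doob} for equation \eqref{eq:main} and determine the sense in which the limit exists. The results are stated in Section~\ref{ssec:results}. They are new already for the $p$-Laplacian.

\subsection{Historical remarks}
The linear theorem grew out of the boundary theory of Fatou, Na\"im \cite{Naim} and Doob \cite{Doob59}. At the boundary, the nonlinear theory behaves differently: Wolff \cite{Wolff} showed that Fatou's theorem fails for bounded $p$-harmonic functions in a half-plane when $p>2$.

For interior singularities, Serrin \cite{Serrin} proved that a positive solution with a nonremovable isolated singularity is comparable to the fundamental solution. Kichenassamy and V\'eron \cite{KV} proved that for the $p$-Laplacian the quotient has a limit. Ma and Qing \cite{MQ} for $p=n$, and Liu, Ma, Qing and Zhong \cite{LMQZ} for $p\le n$, extended this to arbitrary $p$-superharmonic numerators. In \cite{LMQZ} it is also shown that the exceptional sets differ from the usual thin sets. In all these results the denominator is the fundamental solution, so the limit detects only the atom $\mu(\{x\})$. For general measures one has the two-sided bounds of Kilpel\"ainen and Mal\'y \cite{KM94}, and their Orlicz version \cite{CGZG}. We know of no earlier pointwise limit theorem of the type \eqref{eq:doob} for non-atomic $\nu$ when $p\ne2$.

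Kilpel\"ainen, Kuusi and Tuhola-Kujanp\"a\"a \cite{KKT} identified superharmonic functions with local renormalized solutions in the sense of \cite{DMOP}. Chlebicka, Kim, Li and Zhang \cite{CKLZ} did so for Orlicz growth without homogeneity, and developed the balayage theory on which we rely. Very recently, the uniqueness of renormalized solutions was proved by De Filippis, Kuusi and Mingione \cite{DKM} for asymptotically homogeneous operators of $p$-growth with $p>2$, and by Hara \cite{Hara} for the $p$-Laplacian. Both papers allow signed data. They show that two solutions with the \emph{same} measure agree asymptotically, in the sense of energy integrals over high level bands. Our theorem compares solutions with \emph{different} measures, and does so at individual poles.

\subsection{Main results}\label{ssec:results}
Let $\Omega\subset\rn$, $n\ge2$, be open and bounded. Let $g:[0,\infty)\to[0,\infty)$ be continuous and strictly increasing, let $G(s)=\int_0^sg$, and assume
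\begin{equation}\label{eq:G}
pG(s)\le sg(s)\le qG(s),\qquad 1<p\le q<\infty .
\end{equation}
We take $p\le n$, since otherwise there are no poles. The Carath\'eodory field $\cA$ satisfies, with constants $c_1,c_2>0$,
\begin{equation}\label{eq:A1}
(\cA(x,\xi)-\cA(x,\zeta))\cdot(\xi-\zeta)\ge c_1G(|\xi|+|\zeta|)\frac{|\xi-\zeta|^2}{(|\xi|+|\zeta|)^2},\qquad|\cA(x,\xi)|\le c_2g(|\xi|).
\end{equation}
Moreover, there are $m>1$ and a bounded nonincreasing function $\omega\ge0$ such that
\begin{equation}\label{eq:A2}
|\cA(x,s\xi)-s^{m-1}\cA(x,\xi)|\le\omega(|\xi|)g(|\xi|)\quad\text{for }1\le s\le2,\qquad\int_1^\infty\omega(s)^2\frac{\mathrm ds}s<\infty .
\end{equation}
These hypotheses are in force throughout. If $a,b$ are measurable and lie between positive constants, they hold for
\[
a(x)|\xi|^{p-2}\xi,\qquad a(x)|\xi|^{p-2}\log^\alpha(e+|\xi|)\,\xi\quad(\alpha>0),\qquad a(x)|\xi|^{p-2}\xi+b(x)|\xi|^{q-2}\xi,
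\]
with $m=p$, $m=p$ and $m=q$, respectively.

We write $\mu[u]$ for the Riesz measure of an $\cA$-superharmonic function $u$. It splits as $\mu_0[u]+\mu_s[u]$, where the first part vanishes on sets of $G$-capacity zero and the second is carried by such a set. By $\mathrm d\mu/\mathrm d\nu$ we mean the density of the $\nu$-absolutely continuous part of $\mu$. Exceptional sets are measured by the variational $p$-capacity.

\begin{definition}
Let $\theta>0$. A set $E\subset\rn$ is \emph{$\theta$-thin} at $x$ if
\[
\int_0^1\gamma(E,x,r)^\theta\,\frac{\mathrm dr}r<\infty,\qquad\text{where }\gamma(E,x,r):=r^{p-n}\mathrm{cap}_p\big(E\cap B(x,r),B(x,2r)\big).
\]
\end{definition}

The choice $\theta=1/(p-1)$ gives the usual thinness, which describes the fine topology of the $p$-Laplacian \cite{KM94}. We set
\[
\theta_p:=\max\Big\{1,\frac1{p-1}\Big\}.
\]

\begin{theorem}\label{thm:main}
Let $u,v$ be $\cA$-superharmonic in $\Omega$, with Riesz measures $\mu,\nu$. For $\nu$-almost every $x\in\{v=\infty\}$ there is a set $E\supset\{v=\infty\}$, $\theta_p$-thin at $x$, such that
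\begin{equation}\label{eq:limit}
\lim_{y\to x,\ y\notin E}\frac{u(y)}{v(y)}=\Big(\frac{\mathrm d\mu}{\mathrm d\nu}(x)\Big)^{\frac1{m-1}}.
\end{equation}
\end{theorem}

For the $p$-Laplacian with $p\le2$, \eqref{eq:limit} is thus a fine limit, and for $p=2$ it is \eqref{eq:doob}. The change of exponent at $p=2$ is not caused by the method.

\begin{theorem}\label{thm:sharp}
Let $1<p<n$. There are $p$-superharmonic functions $u,v$ in a ball, with mutually singular Riesz measures $\mu$ and $\nu\neq0$, such that at every $x\in\supp\nu$ we have $v(x)=\infty$ and the set $\{u>v\}$ is not $\theta$-thin for any $\theta<\theta_p$. If $p>2$, then $u/v$ has no fine limit at these points.
\end{theorem}

For $p\ge2$ this can also be read off from \cite{LMQZ}. For $p<2$ the example has to be non-atomic; see Remark~\ref{rem:atom}.

A sum of $\cA$-superharmonic functions is in general not $\cA$-superharmonic. At the poles, however, Theorem~\ref{thm:main} yields exact rules for both sums and minima.

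\begin{corollary}\label{cor:lattice}
Let $u,v,\mu,\nu$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[\rm(i)]
\item Let $\rho=\mu+\nu$, and let $w$ be $\cA$-superharmonic with
\[
\mu[w]=\Big[\Big(\frac{\mathrm d\mu}{\mathrm d\rho}\Big)^{\frac1{m-1}}+\Big(\frac{\mathrm d\nu}{\mathrm d\rho}\Big)^{\frac1{m-1}}\Big]^{m-1}\rho .
\]
Then at $(\mu_s+\nu_s)$-almost every point, $(u+v)/w$ tends to $1$ outside a $\theta_p$-thin set.
\item We have $\mu_s[\min\{u,v\}]=\mu_s\wedge\nu_s$.
\end{enumerate}
\end{corollary}

For the Laplacian, (ii) is the concentrated part of Kato's inequality \cite{BP}. For two solutions of the $p$-Laplace equation with the same datum, an identity of this kind is the key step in \cite{Hara}. Our last result is a domination principle.

\begin{theorem}\label{thm:dom}
Let $u,v,\mu,\nu$ be as in Theorem~\ref{thm:main}, and assume that $\{u>v+\eps\}\Subset\Omega$ for every $\eps>0$. If $\mu_s\le\nu_s$ in $\Omega$ and $\mu_0\le\nu_0$ on $\{u>v\}$, then $u\le v$ in $\Omega$.
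\end{theorem}

By Theorem~\ref{thm:main}, the conditions on the measures hold if $v\ge u$ at $\mu$-a.e.\ point where $u$ is finite, and the limit of $v/u$ is at least $1$ at $\mu$-a.e.\ pole of $u$. This is the classical form of the principle. They also hold if $\mu\le\nu$. Hence, under the stated boundary condition, comparison and uniqueness hold for arbitrary nonnegative measures in the Orlicz setting \eqref{eq:G}--\eqref{eq:A2}.

\begin{remark}
Our hypotheses are stronger than those of \cite{CKLZ}, and some asymptotic homogeneity is needed for \eqref{eq:limit}. For $\cA(\xi)=g(|\xi|)\xi/|\xi|$, the function $u_a(x)=\int_{|x|}^1g^{-1}(as^{1-n})\dd s$ has Riesz measure $a|\mathbb S^{n-1}|\delta_0$. Let $p<q<n$, and let $g$ be alternately a multiple of $s^{p-1}$ and of $s^{q-1}$, on intervals whose logarithmic lengths tend to infinity. Then $u_2/u_1$ is close to $2^{1/(p-1)}$ on some arbitrarily small dyadic annuli, and close to $2^{1/(q-1)}$ on others. We do not know whether the integral condition in \eqref{eq:A2} can be replaced by $\omega(\infty)=0$.
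\end{remark}

\subsection{Methods}
The proof of Theorem~\ref{thm:main} has three steps.

\medskip
\noindent\textbf{A finite defect measure.}
In Section~\ref{sec:energy} we show that the failure of the identity $\nabla u=(u/v)\nabla v$ is recorded by a locally finite, absolutely continuous measure. At almost every pole this measure is negligible compared with $\nu$. For power growth, such an estimate appears in \cite{DKM} and \cite[Lemma~6]{Hara}. Both papers also exploit it along specially selected radii, and \cite{DKM} deduces that the quotient has vanishing mean oscillation along them.

\medskip
\noindent\textbf{From selected scales to all scales.}
In Section~\ref{sec:measure} we call a scale charged if the mass of $\nu$ accounts for a fixed share of the growth of $u$ and $v$. At such scales a comparison of truncated energies bounds the mean of $u/v$ in terms of $\mathrm d\mu/\mathrm d\nu$. Charged scales may be very sparse, and vanishing mean oscillation does not prevent a drift in between. We exclude a drift by showing that the growth of $u$ and $v$ decays geometrically along every run of uncharged scales.

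\medskip
\noindent\textbf{From measure to capacity.}
In Section~\ref{sec:thin} a Caccioppoli inequality gives a contracting recursion for the size of the exceptional set. Its source terms are summed by Fubini's theorem, which moves the centre of the balls from the pole to a point where $v$ is finite. This produces the exponent $\theta_p$, whose optimality is proved in the same section. The applications are derived in Section~\ref{sec:dom}.

\section{Preliminaries}

We abbreviate $\cA(\xi)=\cA(x,\xi)$ and $\cE(\xi)=\cA(\xi)\cdot\xi$, so that $\cE(\xi)\approx G(|\xi|)$. Integrals without an indicated measure are Lebesgue integrals. The constants $c,C>0$ may vary from one occurrence to the next.

\subsection{The growth function and the operator}
By \eqref{eq:G}, $K^pG(s)\le G(Ks)\le K^qG(s)$ for $K\ge1$. Up to constants, $g$ satisfies the same inequalities with exponents $p-1$ and $q-1$. Young's inequality takes the form
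\begin{equation}\label{eq:young}
g(a)\,b\,\eta^{L-1}\le\eps G(a)\eta^L+C_\eps G(b)\qquad(a,b\ge0,\ 0\le\eta\le1,\ L\ge q).
\end{equation}
On a ball $B$ of radius $r$ we use the Poincar\'e inequality $\int_BG(|\phi|/r)\le C\int_BG(|\nabla\phi|)$, valid if $\phi\in W^{1,G}_0(B)$ or if $\phi\in W^{1,G}(B)$ vanishes on half of $B$.

\begin{lemma}\label{lem:alg}
Let $\Lambda\ge2$ and $1/\Lambda\le s\le\Lambda$. Then
\begin{equation}\label{eq:hom}
|\cA(s\zeta)-s^{m-1}\cA(\zeta)|\le C_\Lambda\,\omega(|\zeta|/\Lambda)\,g(|\zeta|).
\end{equation}
If moreover $|\xi-s\zeta|\le\eps|\zeta|$ with $0<\eps\le1$, then
\begin{equation}\label{eq:near}
|\cA(\xi)\cdot\zeta-s^{m-1}\cE(\zeta)|+|\cE(\xi)-s^m\cE(\zeta)|\le C_\Lambda\Big(\sqrt\eps+\omega\Big(\frac{|\zeta|}{2\Lambda}\Big)\Big)G(|\zeta|).
\end{equation}
\end{lemma}

\begin{proof}
For $s\ge1$, \eqref{eq:hom} follows by iterating \eqref{eq:A2}. For $s<1$, apply this case to $s\zeta$ and $1/s$. Next, let $s_\pm=s\mp\sqrt\eps/(2\Lambda)$. Since $\xi-s_\pm\zeta=(\xi-s\zeta)\pm\sqrt\eps\,\zeta/(2\Lambda)$, monotonicity gives
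\[
\pm\big(\cA(\xi)-\cA(s_\pm\zeta)\big)\cdot\zeta\ge-C_\Lambda\sqrt\eps\,G(|\zeta|).
\]
Together with \eqref{eq:hom} for $s_\pm$ and $2\Lambda$, this bounds the first term in \eqref{eq:near}. For the second, use in addition $|\cE(\xi)-s\cA(\xi)\cdot\zeta|\le C_\Lambda\eps G(|\zeta|)$.
\end{proof}

\subsection{Superharmonic functions and their Riesz measures}
A lower semicontinuous function $w:\Omega\to(-\infty,\infty]$ is \emph{$\cA$-superharmonic} if it is not identically infinite in any component, and obeys the comparison principle with continuous weak solutions of $\DIV\cA(\nabla h)=0$ on open sets $U\Subset\Omega$. The class is closed under minima and the addition of constants. The gradient $\nabla w$ is defined through truncations. We use the following known results.

\begin{proposition}\label{prop:known}
Let $w$ be $\cA$-superharmonic in $\Omega$.
\begin{enumerate}[\rm(i)]
\item Each $\min\{w,k\}$ is a weak supersolution in $W^{1,G}_{\rm loc}(\Omega)$, and $g(|w|),g(|\nabla w|)\in L^1_{\rm loc}(\Omega)$.
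\item The function $w$ is $G$-quasicontinuous, the set $\{w=\infty\}$ has $G$-capacity zero, and $\mu_s[w]$ is the restriction of $\mu[w]$ to this set.
\item If $\varphi\in C_c^\infty(\Omega)$ and $h$ is Lipschitz with $h'$ compactly supported, then
\[
\int\cA(\nabla w)\cdot\nabla(h(w)\varphi)=\int h(w)\varphi\dd\mu[w].
\]
\item If $w\ge0$ in $B(y,2R)\subset\Omega$, $R<1$, and $\cW=\int_0^Rg^{-1}\big(s^{1-n}\mu[w](B(y,s))\big)\dd s$, then
\[
c(\cW-R)\le w(y)\le C\big(\textstyle\inf_{B(y,R)}w+\cW+R\big).
\]
\item If $w$ is nonnegative and bounded and $U\Subset\Omega$ is open, then the balayage of $w$ relative to $U$ is a nonnegative $\cA$-superharmonic function in $W^{1,G}_0(\Omega)$. It equals $w$ in $U$ and is $\cA$-harmonic in $\Omega\setminus\overline U$.
\end{enumerate}
Moreover, every finite nonnegative measure on $\Omega$ is the Riesz measure of a nonnegative $\cA$-superharmonic function.
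\end{proposition}

In \cite{CKLZ}, see Lemmas 2.6 and 4.19 for (i), Theorems 1.3, 1.4 and Proposition 5.3 for (ii), Theorem 1.7 and Corollary 5.4 for (iii), Proposition 4.12 and Theorem 4.15 for (v), and Corollary 3.6 for the last statement. Item (iv) is from \cite{CGZG}; see also \cite[Lemma 5.1]{CKLZ}.

The Sobolev $p$-capacity is at most a constant times the $G$-capacity, as one sees by replacing a competitor $\phi$ with $\min\{(2\phi-1)_+,1\}$. Hence the first two assertions of (ii) also hold for the $p$-capacity.

\subsection{Local estimates}

\begin{lemma}\label{lem:local}
Let $B$ be a ball of radius $r$, let $w\ge0$ be $\cA$-superharmonic in $4B$, and let $\ell>0$ satisfy $\inf_Bw\le\ell$. Put $M=r^{n-1}g(\ell/r)$. There are $C,\alpha>0$, depending only on $n,p,q,c_1,c_2$, such that
\begin{enumerate}[\rm(a)]
\item $\mu[w](B)\le CM$, and $\int_{B\cap\{w<k\}}G(|\nabla w|)\le CkM$ for all $k>0$;
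\item $|B\cap\{w>K\ell\}|\le CK^{1-p}|B|$ for all $K\ge1$;
\item $r^{-1}\int_Fg(|\nabla w|)\le CM(|F|/|B|)^\alpha$ for all measurable $F\subset B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_0$ be the centre of $B$. Passing to $w(x_0+r\,\cdot)/\ell$, to the field $\cA(x_0+r\,\cdot,\ell\xi/r)/g(\ell/r)$ and to $g(\ell\,\cdot/r)/g(\ell/r)$ preserves \eqref{eq:G} and \eqref{eq:A1}. So we may assume that $B$ is the unit ball and $\ell=g(1)=1$. We may also assume that $w$ is bounded, because $\mu[\min\{w,k\}]\rightharpoonup\mu[w]$ as $k\to\infty$.

Let $h$ be the balayage of $w$ relative to $B$ in $4B$. By the minimum principle, $\min_{\partial(2B)}h\le1$. Harnack's inequality \cite{Lie} gives $h\le C$ on $3B\setminus\frac54B$. By Caccioppoli's inequality, the integral of $G(|\nabla h|)$ over $\frac52B\setminus\frac32B$ is at most $C$. Since $\mu[h]$ is carried by $\overline B$, testing with a cutoff function yields $\mu[h](4B)\le C$. Testing with $h_k=\min\{h,k\}$ then gives $\int_{4B}G(|\nabla h_k|)\le Ck$. As $h=w$ in $B$, this proves (a).

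Let $n'=n/(n-1)$. By the Sobolev, Young and Poincar\'e inequalities,
\[
\|G(h_k)\|_{L^{n'}}\le C\int g(h_k)|\nabla h_k|\le Ck .
\]
Thus $|\{h\ge k\}|\le Cg(k)^{-n'}$, which implies (b). For $s\ge1$ take $k=s^{1-\beta}$, with $\beta>0$ small. Then
\[
|\{|\nabla h|>s\}|\le\frac{Ck}{G(s)}+\frac C{g(k)^{n'}}\le\frac C{g(s)}\Big(s^{-\beta}+s^{\beta(q-1)n'-\frac{p-1}{n-1}}\Big)\le\frac{Cs^{-\beta}}{g(s)} .
\]
Dyadic summation gives $\int_Fg(|\nabla h|)\le C(s^{q-1}|F|+s^{-\beta})$. Optimizing in $s$ proves (c).
\end{proof}

Let $r_j=4^{-j}$ and $B_j=B_j(x)=B(x,r_j)$. For an $\cA$-superharmonic function $w$ and $j\ge 1$ with $B_{j-1}\Subset\Omega$, define the following functions of $x$:
\[
\lambda^w_j=\inf_{B_j}w,\qquad d^w_j=\lambda^w_j-\lambda^w_{j-1},\qquad b^w_j=r_j\,g^{-1}\big(r_j^{1-n}\mu[w](B_j)\big).
\]
By lower semicontinuity, $\lambda_j^w(x)$ increases to $w(x)$.

\begin{lemma}\label{lem:discrete}
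We have $b^w_j\le Cd^w_j$ and, for $l\ge j$,
\[
\sum_{i=j}^ld^w_i\le C\Big(d_j^w+r_j+\sum_{i=j+1}^lb^w_i\Big).
\]
\end{lemma}

\begin{proof}
The function $w'=w-\lambda^w_{j-1}$ is nonnegative in $4B_j$. Lemma~\ref{lem:local}(a) with $\ell\downarrow d_j^w$ gives the first inequality.

By the weak type estimate for the maximal function, there is $y\in B_{l+1}$ such that $\mu[w](B(y,s))\le C(s/r_l)^n\mu[w](B_l)$ for all $s\le r_l/2$. Apply Proposition~\ref{prop:known}(iv) to $w'$ at $y$ with $R=r_j/2$. For $j\le i\le l$ we have $B(y,r_i/2)\subset B_i$, and hence $\cW\le C\sum_{i=j}^lb_i^w$. By Lemma~\ref{lem:local}(b), $\inf_{B(y,R)}w'\le C(d_j^w+r_j)$. It remains to note that $\sum_{i=j}^ld_i^w\le w'(y)$ and $b_j^w\le Cd_j^w$.
\end{proof}

\section{Quotients have a finite defect measure}\label{sec:energy}

From now until the end of Section~\ref{ssec:rec}, $u,v\ge1$ are $\cA$-superharmonic in $\Omega$, with Riesz measures $\mu,\nu$. Almost everywhere we define
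\[
t=\frac uv,\qquad N=|\nabla u|+|\nabla v|,\qquad Z=\nabla u-t\nabla v,\qquad z=\frac{|Z|}N,
\]
with $z=0$ where $N=0$. For an integer $\Lambda\ge2$ let
\[
S_\Lambda=\{1/\Lambda<t<\Lambda\},\qquad\tau=\min\{\max\{t,1/\Lambda\},\Lambda\}.
\]
On $S_\Lambda$ we have $z\le\Lambda$ and $N\le(\Lambda+1)|\nabla v|+zN$. Therefore, on $S_\Lambda$,
\begin{equation}\label{eq:N}
N\le C_\Lambda|\nabla v|\ \text{ where }z\le\tfrac12,\qquad\text{and}\qquad G(N)\le C_\Lambda\big(G(|\nabla v|)+G(N)z^2\big).
\end{equation}

\begin{proposition}\label{prop:energy}
We have $\tau\in W^{1,G}_{\rm loc}(\Omega)$ and $\nabla\tau=\mathbf 1_{S_\Lambda}Z/v$. The measure
\[
\mathrm d\sigma_\Lambda:=\mathbf 1_{S_\Lambda}\frac{G(N)z^2}v\dd x
\]
is locally finite in $\Omega$.
\end{proposition}

\begin{proof}
Let $\varphi\in C_c^\infty(\Omega)$ be nonnegative and $F=\supp\varphi$. Constants may depend on $u,v,\varphi,\Lambda$. By Lemma~\ref{lem:local}(a),
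\begin{equation}\label{eq:trunc}
\int_{F\cap\{w<k\}}G(|\nabla w|)\le Ck\qquad(w\in\{u,v\},\ k>0).
\end{equation}
Summing over dyadic levels gives $\int_FG(|\nabla w|/w)\le\int_Fw^{-p}G(|\nabla w|)<\infty$. Hence $\log u,\log v\in W^{1,G}_{\rm loc}(\Omega)$. The claims on $\tau$ follow, as it is a Lipschitz function of $\log u-\log v$.

By \eqref{eq:A1} and \eqref{eq:hom}, on $S_\Lambda$ we have
\[
\big(\cA(\nabla u)-t^{m-1}\cA(\nabla v)\big)\cdot Z\ge cG(N)z^2-C\bar\omega\,g(|\nabla v|)Nz,\qquad\bar\omega:=\omega(|\nabla v|/\Lambda).
\]
Since $g(|\nabla v|)N\le qG(N)$, the last term is at most $\frac c4G(N)z^2+C\bar\omega^2g(|\nabla v|)N$. By \eqref{eq:young} and \eqref{eq:N}, $g(|\nabla v|)N\le\eps G(N)z^2+C_\eps G(|\nabla v|)$. As $\omega$ is bounded, we arrive at
\begin{equation}\label{eq:pointwise}
\big(\cA(\nabla u)-t^{m-1}\cA(\nabla v)\big)\cdot Z\ge\tfrac c2G(N)z^2-C\bar\omega^2G(|\nabla v|).
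\end{equation}

Suppose first that $u,v$ are bounded. Test the supersolution $u$ with $\varphi(\Lambda-\tau)$ and the supersolution $v$ with $\varphi\tau^m/m$. Adding the results and using \eqref{eq:pointwise}, we get
\begin{equation}\label{eq:sigma}
\int\varphi\dd\sigma_\Lambda\le C\int_F\big(g(|\nabla u|)+g(|\nabla v|)\big)+C\int_F\bar\omega^2\frac{G(|\nabla v|)}v,
\end{equation}
where $C$ is independent of $u,v$. Applying this to $\min\{u,k\}$ and $\min\{v,k\}$ and using Fatou's lemma, we obtain \eqref{eq:sigma} in general.

The first integral on the right is finite. In the second, the integrand is at most $Cg(v)\in L^1(F)$ where $|\nabla v|\le v$. By \eqref{eq:trunc}, the set $\{|\nabla v|>v,\ 2^i\le v<2^{i+1}\}$ contributes at most $C\omega(2^i/\Lambda)^2$. This is summable by \eqref{eq:A2}.
\end{proof}

\section{Exceptional sets have density zero}\label{sec:measure}

We call a point $x\in\supp\nu$ with $v(x)=\infty$ a \emph{typical pole} if, as $r\to0$,
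\begin{equation}\label{eq:typical}
\frac{\mu(B(x,r))}{\nu(B(x,r))}\to f(x)<\infty,\qquad\frac{\nu(B(x,r)\cap\{v<\infty\})}{\nu(B(x,r))}\to0,\qquad\frac{\sigma_\Lambda(B(x,r))}{\nu(B(x,r))}\to0
\end{equation}
for all integers $\Lambda\ge2$. Since $\sigma_\Lambda(\{v=\infty\})=0$, the Lebesgue--Besicovitch theorem shows that $\nu$-a.e.\ pole is typical, with $f=\mathrm d\mu/\mathrm d\nu$. We put $\kappa=f(x)^{1/(m-1)}$. This section is devoted to the following statement.

\begin{proposition}\label{prop:density}
If $x$ is a typical pole and $a>\kappa$, then $|B_j\cap\{u>av\}|/|B_j|\to0$ as $j\to\infty$.
\end{proposition}

Fix a typical pole $x$. In this section $j$ is always large, and constants may depend on $x,u,v,\Lambda$, but not on $j$. Set
\[
\lambda_j=\lambda_j^v,\qquad e_j=d_j^u+d_j^v+r_j,\qquad M_j=r_j^{n-1}g(e_j/r_j),\qquad\tau_j=\fint_{B_j}\tau .
\]
By \eqref{eq:typical} and Lemma~\ref{lem:discrete}, $b_j^u\le Cb_j^v\le Cd_j^v$. The same lemma, started at a fixed index, then gives $\lambda_j^u\le C\lambda_j$. Lemma~\ref{lem:local}(b) gives $\lambda_j\le C\lambda_{j-1}$. Consequently, for $w\in\{u,v\}$ and $K\ge1$,
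\begin{equation}\label{eq:size}
e_j\le C\lambda_{j-1},\qquad|B_j\cap\{w>K\lambda_j\}|\le CK^{1-p}|B_j|,
\end{equation}
with $C$ independent of $\Lambda$. Lemma~\ref{lem:local} also applies to $w-\lambda_{j-1}^w$ with $B=B_j$, $\ell=e_j$ and $M=M_j$, and this is how we use it below. In particular $\nu(B_j)\le CM_j$, so that $\sigma_\Lambda(B_j)=o(M_j)$.

We take $\Lambda$ so large that, by \eqref{eq:size}, $t\le\Lambda/2$ on at least half of $B_j$. Then $\tau_j\le\frac34\Lambda$.

\begin{lemma}\label{lem:vmo}
As $j\to\infty$, we have $\int_{B_j}G(\lambda_j|\nabla\tau|)=o(\lambda_jM_j)$ and $\fint_{B_j}|\tau-\tau_j|\to0$.
\end{lemma}

\begin{proof}
Let $0<\eps<\frac12$. Distinguishing $z\le\eps$ from $z>\eps$ and using \eqref{eq:N}, we find on $B_j\cap S_\Lambda$ that
\[
G(\lambda_j|\nabla\tau|)\le(\lambda_j/v)^pG(zN)\le C\eps(\lambda_j/v)^pG(|\nabla v|)+C\eps^{-2}(\lambda_j/v)G(N)z^2 .
\]
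By Lemma~\ref{lem:local}(a), summed over the levels $2^i\lambda_j$, the integral over $B_j$ is at most $C\eps\lambda_jM_j+C\eps^{-2}\lambda_j\sigma_\Lambda(B_j)$. This gives the first claim. By \eqref{eq:size}, $\lambda_jM_j\le Cr_j^nG(\lambda_j/r_j)$. Jensen's inequality thus shows that $r_j\fint_{B_j}|\nabla\tau|\to0$, and Poincar\'e's inequality gives the second claim.
\end{proof}

Let $\delta>0$ be a small number, to be fixed in the proof of Proposition~\ref{prop:density}. We say that the index $j$ is \emph{charged} if $b^v_{j+1}\ge\delta e_j$.

\begin{lemma}\label{lem:charged}
If $\tau_j\to t_0>1/\Lambda$ along a sequence of charged indices, then $t_0\le\kappa$.
\end{lemma}

\begin{proof}
We work along this sequence. Let $\varphi\in C_c^\infty(\frac12B_j)$ be radially nonincreasing about $x$, with $\varphi=1$ on $B_{j+1}$ and $|\nabla\varphi|\le C/r_j$. Since $j$ is charged, $V_j:=\int\varphi\dd\nu$ is comparable to $M_j$. Integrating \eqref{eq:typical} over the levels of $\varphi$ gives
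\[
\int\varphi\dd\mu=(f(x)+o(1))V_j,\qquad\int_{\{v=\infty\}}\varphi\dd\nu=(1+o(1))V_j .
\]
Fix $K\ge1$ and a small $\eps>0$ with $[t_0-2\eps,t_0+2\eps]\subset(1/\Lambda,\Lambda)$. Put $k=K\lambda_j$.

Let $w\in\{u,v\}$. Splitting $B_j$ according to whether $w\le\sqrt K\lambda_j$, and using \eqref{eq:size} and Lemma~\ref{lem:local}(c), we get
\[
\int\min\{w,\Lambda k\}\,|\cA(\nabla w)||\nabla\varphi|\le\eps_K\,kV_j,\qquad\eps_K:=C\big(K^{-1/2}+K^{-\alpha(p-1)/2}\big).
\]
Hence Proposition~\ref{prop:known}(iii), with $h$ a truncation, yields
\begin{align}
\int_{\{u<(t_0+2\eps)k\}}\varphi\,\cE(\nabla u)&\le\big((t_0+2\eps)f(x)+\eps_K+o(1)\big)kV_j,\label{eq:Eu}\\
\int_{\{v<k\}}\varphi\,\cE(\nabla v)&\ge\big(1-\eps_K-o(1)\big)kV_j.\label{eq:Ev}
\end{align}

Consider the set
\[
P=\{v<k,\ |t-t_0|<2\eps,\ z\le\eps,\ |\nabla v|\ge1/\eps\}.
\]
We claim that
\begin{equation}\label{eq:offP}
\int_{(\frac12B_j\cap\{v<k\})\setminus P}G(|\nabla v|)=o(kM_j).
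\end{equation}
The part where $|\nabla v|<1/\eps$ contributes $O(r_j^n)$, whereas $kM_j\ge g(1)r_j^{n-1}$. The part where $|t-t_0|<2\eps$ and $z>\eps$ contributes at most $\eps^{-2}k\sigma_\Lambda(B_j)$. On the remaining part, the function
\[
\chi=\min\{(|\tau-t_0|-\eps)_+/\eps,1\}
\]
equals $1$. By Lemma~\ref{lem:vmo}, $\chi$ vanishes on half of $B_j$. Take $\eta\in C_c^\infty(B_j)$ with $0\le\eta\le1$, $\eta=1$ on $\frac12B_j$ and $|\nabla\eta|\le C/r_j$. Test the supersolution $\min\{v,k\}$ with $(k-v)_+(\eta\chi)^q$. By \eqref{eq:young} and Poincar\'e's inequality,
\[
\int_{\{v<k\}}G(|\nabla v|)(\eta\chi)^q\le C\int_{B_j}G(k|\nabla(\eta\chi)|)\le C\int_{B_j}G(k|\nabla\chi|)\le C_{K,\eps}\int_{B_j}G(\lambda_j|\nabla\tau|).
\]
Now \eqref{eq:offP} follows from Lemma~\ref{lem:vmo}.

On $P$ we have $u<(t_0+2\eps)k$ and, by \eqref{eq:N}, $|\nabla u-t_0\nabla v|\le C\eps|\nabla v|$. By \eqref{eq:near}, $\cE(\nabla u)\ge(t_0^m-\eps')\cE(\nabla v)$ on $P$, where $\eps'$ is independent of $j,K$ and tends to $0$ with $\eps$. Combining this with \eqref{eq:Eu}--\eqref{eq:offP} and letting $j\to\infty$, we obtain
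\[
(t_0^m-\eps')(1-\eps_K)\le(t_0+2\eps)f(x)+\eps_K .
\]
Letting $K\to\infty$ and $\eps\to0$ gives $t_0^{m-1}\le f(x)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
Suppose that none of the indices $h,\dots,l$ is charged. Lemma~\ref{lem:discrete}, applied to $u$ and $v$, gives
\[
\sum_{i=h}^le_i\le Ce_h+C\sum_{i=h+1}^lb_i^v\le Ce_h+C\delta\sum_{i=h}^{l}e_i .
\]
We fix $\delta$ so that $C\delta\le\frac12$. Then, with a constant $C_0>1$,
\begin{equation}\label{eq:run}
\Sigma_h:=\sum_{i=h}^le_i\le C_0e_h .
\end{equation}
Since $v(x)=\infty$, the series $\sum e_i$ diverges. Hence there are infinitely many charged indices.

Given a large $l$, let $j\le l$ be the last charged index, so that $j\to\infty$ with $l$. Fix an integer $J\ge1$ and put $i=\min\{l,j+J\}$. By Lemma~\ref{lem:vmo}, $\tau_i-\tau_j\to0$ as $l\to\infty$.

We next compare $\tau_l$ with $\tau_i$, and may assume $l>i=j+J$. For $j<h\le l$, \eqref{eq:run} says that $\Sigma_{h+1}\le\vartheta\Sigma_h$ with $\vartheta=1-1/C_0$. By \eqref{eq:size},
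\[
\Sigma_i\le\vartheta^{J-1}C_0e_{j+1}\le C\vartheta^J\lambda_j .
\]
Let $h\in\{i,l\}$ and $K=\vartheta^{-J/2}$. By Lemma~\ref{lem:local}(b), outside a subset of $B_h$ of measure at most $CK^{1-p}|B_h|$ we have
\[
0\le w-\lambda^w_{i-1}\le(\lambda_{h-1}^w-\lambda_{i-1}^w)+Ke_h\le K\Sigma_i\le C\vartheta^{J/2}\lambda_j\qquad(w\in\{u,v\}).
\]
As a function of the values $(u,v)$ with $v\ge\lambda_j$, $\tau$ is bounded, and is Lipschitz with constant $C/\lambda_j$. So both $\tau_i$ and $\tau_l$ lie within $C(\vartheta^{J/2}+\vartheta^{J(p-1)/2})$ of its value at $(\lambda_{i-1}^u,\lambda_{i-1}^v)$.

Let $l\to\infty$ and then $J\to\infty$. By Lemma~\ref{lem:charged},
\[
\limsup_{l\to\infty}\tau_l\le\max\{\kappa,1/\Lambda\}.
\]
We may assume that $1/\Lambda<a<\Lambda$. The proposition then follows from the second claim of Lemma~\ref{lem:vmo}.
\end{proof}

\section{Exceptional sets are thin}\label{sec:thin}

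\subsection{A recursion with summable sources}\label{ssec:rec}
For an integer $\Lambda\ge2$ define
\[
D_j(x)=\int_{B_j(x)}\frac{\mathrm d\sigma_\Lambda(y)}{r_j^{n-1}g(v(y)/r_j)} .
\]
All series below start at a sufficiently large index.

\begin{lemma}\label{lem:sum}
For $\nu$-almost every pole $x$ of $v$ and every $\Lambda$, we have $\sum_jD_j(x)^{\theta_p}<\infty$.
\end{lemma}

\begin{proof}
We omit the superscript $v$ from $\lambda_j,d_j,b_j$. Let $F\subset\Omega$ be compact, and let $F'\subset\Omega$ be a compact neighbourhood of $F$. For $y\in F'$ with $v(y)<\infty$ we have $b_j(y)\le Cd_j(y)$ and $\sum_jd_j(y)\le v(y)$. In particular,
\begin{equation}\label{eq:kernel}
\frac{\nu(B_j(y))}{r_j^{n-1}g(v(y)/r_j)}=\frac{g(b_j(y)/r_j)}{g(v(y)/r_j)}\le C\Big(\frac{b_j(y)}{v(y)}\Big)^{p-1}.
\end{equation}
If $p\ge2$, Fubini's theorem and Proposition~\ref{prop:energy} give
\[
\int_F\sum_jD_j\dd\nu\le C\int_{F'}\sum_j\Big(\frac{d_j}v\Big)^{p-1}\dd\sigma_\Lambda\le C\sigma_\Lambda(F')<\infty .
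\]

Let $p<2$ and put $\beta_j=b_j/\lambda_j\le C$. At a typical pole, $\sigma_\Lambda(B_j)\le\nu(B_j)$ for large $j$. Hence $D_j\le g(b_j/r_j)/g(\lambda_j/r_j)\le C\beta_j^{p-1}$, and so
\[
D_j^{1/(p-1)}\le CD_j\beta_j^{2-p}.
\]
If $|x-y|<r_j$, then $B_j(x)\subset B_{j-1}(y)$. Thus $\lambda_j(x)\ge\lambda_{j-1}(y)$, and both $b_j(x)$ and $b_j(y)$ are at most $Cb_{j-1}(y)\le Cd_{j-1}(y)$. By Fubini's theorem and \eqref{eq:kernel},
\[
\int_F\sum_jD_j\beta_j^{2-p}\dd\nu\le C\int_{F'}v^{1-p}\sum_jd_{j-1}\lambda_{j-1}^{p-2}\dd\sigma_\Lambda\le C\sigma_\Lambda(F').
\]
In the last step we used $\sum_j(\lambda_{j-1}-\lambda_{j-2})\lambda_{j-1}^{p-2}\le\int_0^vs^{p-2}\dd s$.
\end{proof}

\begin{lemma}\label{lem:cap}
Let $x$ be a typical pole and $\theta\ge1$. If $\sum_jD_j(x)^\theta<\infty$ for every $\Lambda$, then $\{u>a'v\}$ is $\theta$-thin at $x$ for every $a'>\kappa$.
\end{lemma}

\begin{proof}
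Choose $a\in(\kappa,a')$ and $\Lambda$ with $1/\Lambda<a<a'<\Lambda$. Write $r=r_j$ and $L=q+1>2$, and set
\[
\chi=\min\Big\{\frac{(t-a)_+}{a'-a},1\Big\},\qquad S=\{a<t<a'\},\qquad\Gamma=\frac{G(N)}{G(v/r)},\qquad Y_j=\fint_{B_j}\chi^L .
\]
Then $|\nabla\chi|\le C\mathbf 1_SzN/v$ and, by \eqref{eq:G},
\begin{equation}\label{eq:Dj}
\fint_{B_j}\mathbf 1_S\Gamma z^2\le CD_j .
\end{equation}

The function $\psi(s)=s/G(s/r)$ satisfies $-\psi'(s)\ge(p-1)/G(s/r)$. With $\eta$ as in the proof of Lemma~\ref{lem:charged}, test the supersolution $v_k=\min\{v,k\}$ with $\psi(v_k)(\eta\chi)^L$. This gives
\[
\int_{\{v<k\}}\frac{G(|\nabla v|)}{G(v/r)}(\eta\chi)^L\le C\int_{\{v<k\}}\frac{g(|\nabla v|)}{G(v/r)}\Big(\mathbf 1_SzN\chi^{L-1}\eta^L+\frac vr\chi^L\eta^{L-1}\Big).
\]
On $S$, by \eqref{eq:N},
\[
g(|\nabla v|)zN\chi^{L-1}\le qG(N)z\chi^{L-1}\le\eps G(|\nabla v|)\chi^L+C_\eps G(N)z^2 .
\]
By \eqref{eq:young}, $g(|\nabla v|)\frac vr\eta^{L-1}\le\eps G(|\nabla v|)\eta^L+C_\eps G(v/r)$. We absorb the terms with $\eps$, let $k\to\infty$, and use \eqref{eq:N} and \eqref{eq:Dj}. The result is
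\begin{equation}\label{eq:cacc}
\fint_{\frac12B_j}\mathbf 1_S\Gamma\chi^L\le C(D_j+Y_j).
\end{equation}

Let $s=rN/v$. Where $s\ge1$ we have $s\le s^p\le\Gamma$, so $\chi^{L-1}sz\le\Gamma(\chi^L+z^2)$. At points of $S$ where $s<1$ we have $s^q\le\Gamma$, so $\chi^{L-1}sz\le\chi^L+(sz)^L\le\chi^L+C\Gamma z^2$. In both cases $s^p\le1+\Gamma$. Consequently,
\[
r|\nabla\chi^L|+r^p|\nabla\chi^{L+1}|^p\le C\big(\chi^L+\mathbf 1_S\Gamma(\chi^L+z^2)\big).
\]
By \eqref{eq:Dj} and \eqref{eq:cacc},
\begin{equation}\label{eq:grad}
\fint_{\frac12B_j}\big(r|\nabla\chi^L|+r^p|\nabla\chi^{L+1}|^p\big)\le C(D_j+Y_j).
\end{equation}

By Proposition~\ref{prop:density}, the density $\eps_j$ of $\{\chi>0\}$ in $\frac12B_j$ tends to $0$. H\"older's inequality and the Sobolev--Poincar\'e inequality for $\chi^L$ give, for large $j$,
\[
Y_{j+1}\le C\eps_j^{1/n}\fint_{\frac12B_j}r|\nabla\chi^L|\le\tfrac12(D_j+Y_j).
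\]
Since $(D_j)\in\ell^\theta$, it follows that $(Y_j)\in\ell^\theta$.

By Proposition~\ref{prop:known}(ii), $\chi^{L+1}$ is $p$-quasicontinuous and equals $1$ quasieverywhere on $\{u>a'v\}$. For $r_{j+2}\le R\le r_{j+1}$, its product with a cutoff function for $B(x,R)\subset B(x,2R)$ is therefore admissible for the capacity; see \cite[Chapter~4]{HKM}. By \eqref{eq:grad}, $\gamma(\{u>a'v\},x,R)\le C(D_j+Y_j)$. This proves the lemma.
\end{proof}

\subsection{The limit theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statement is local. At a pole $x$ we have $v(y)\to\infty$ as $y\to x$, so adding a constant to $u$ and $v$ does not affect \eqref{eq:limit}. Hence we may assume $u,v\ge1$. By Lemmas~\ref{lem:sum} and~\ref{lem:cap}, at $\nu$-a.e.\ pole the set $\{u>av\}$ is $\theta_p$-thin for every $a>\kappa$.

By Proposition~\ref{prop:known}(ii), $\mu$-a.e.\ pole of $v$ is a pole of $u$. Moreover, every $\mu$-null subset of $\{f>0\}$ is $\nu$-null. So at $\nu$-a.e.\ pole with $f(x)>0$, the previous conclusion also holds with $u$ and $v$ interchanged, and with $1/\kappa$ in place of $\kappa$. Thus, at $\nu$-a.e.\ pole $x$, all the sets
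\[
E_i=\{v<\infty,\ |u/v-\kappa|>1/i\},\qquad i\in\mathbb N,
\]
are $\theta_p$-thin.

Since $p\le n$, we have $\gamma(B(x,s),x,r)\to0$ as $s\to0$ for fixed $r$. By dominated convergence, we can choose $s_i>0$ such that $\gamma(E_i\cap B(x,s_i),x,\cdot)$ has norm at most $2^{-i}$ in $L^{\theta_p}((0,1),\mathrm dr/r)$. By subadditivity of the capacity,
\[
E=\{v=\infty\}\cup\bigcup_i\big(E_i\cap B(x,s_i)\big)
\]
is $\theta_p$-thin at $x$, and \eqref{eq:limit} holds.
\end{proof}

\begin{remark}\label{rem:atom}
Let $G(s)=s^p/p$ with $p<n$, and let $x$ be an atom of $\nu$. By Lemma~\ref{lem:discrete}, $v(y)\ge c|y-x|^{(p-n)/(p-1)}$ near $x$. Hence $D_j\le C\int_{B_j}(|y-x|/r_j)^{n-p}\dd\sigma_\Lambda(y)$, which is summable. So at an atom the set $E$ can be taken $1$-thin for every $p$. For the $p$-Laplacian this recovers the limit found in \cite{LMQZ}.
\end{remark}

\subsection{The exponent is optimal}

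\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We specify finite measures $\mu,\nu$, and let $u,v$ be nonnegative $p$-superharmonic functions in $B(0,10)$ with these Riesz measures. All bounds for $u$ and $v$ below come from Proposition~\ref{prop:known}(iv).

\emph{The case $p\ge2$.} Let $\nu=\delta_0$ and $\mu=\sum_{j\ge3}a_j\delta_{x_j}$, where $|x_j|=2^{-j}$ and $a_j=1/(j\log^2j)$. Near the origin,
\[
v(y)\approx|y|^{\frac{p-n}{p-1}},\qquad u(y)\ge ca_j^{\frac1{p-1}}|y-x_j|^{\frac{p-n}{p-1}}-C .
\]
Hence $u>v$ in $B(x_j,c\,2^{-j}a_j^{1/(n-p)})$ for large $j$. This gives $\gamma(\{u>v\},0,r)\ge ca_j$ for $2^{1-j}\le r\le2^{2-j}$, and $\sum a_j^\theta=\infty$ for $\theta<1$.

Let $p>2$. Every thin set is then $1$-thin, so by Theorem~\ref{thm:main} a fine limit of $u/v$ at the origin could only be $0$. This is impossible, because $\{u>v\}$ is not thin.

\emph{The case $p<2$.} Since $0<n-p<n-1$, the standard Cantor construction gives a probability measure $\nu$, with compact support $F\subset\{y_n=0\}\cap B(0,1)$, such that
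\[
\nu(B(x,r))\approx r^{n-p}\log^{1-p}(e/r)\qquad(x\in F,\ 0<r\le1).
\]
Its Wolff potential is infinite on $F$. At a small distance $d$ from $F$ it is comparable to $\ell(d):=\log\log(1/d)$. Let $A=2+2/(p-1)$, and define $h_i$ and $s_i$ by $\ell(h_i)=i$ and $\ell(s_i)=i^A$. Let $\nu_i$ be the translate of $\nu$ by $(0,\dots,0,h_i)$, and let $U_i$ be the $s_i$-neighbourhood of $\supp\nu_i$. We take $\mu=\sum_{i\ge1}i^{-2}\nu_i$, which is singular to $\nu$. For large $i$ we have $v\le Ci$ and $u\ge ci^2$ on $U_i$, so $U_i\subset\{u>v\}$.

Let $x\in F$ and $4h_i<r<1$. Restrict $\nu_i$ to the corresponding translate of $B(x,r/4)$, and mollify at scale $s_i/2$. The resulting measure $\rho$ is supported in $U=U_i\cap B(x,r)$. It has mass $\nu(B(x,r/4))$, and its Wolff potential $\cW$ is everywhere at most $Ci^A$. Wolff's inequality \cite{HW} states that $\|\rho\|_{W^{-1,p'}(\rn)}^{p'}\le C\int\cW\dd\rho$. Therefore
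\[
\rho(U)\le C\big(i^A\rho(U)\big)^{1/p'}\mathrm{cap}_p(U,B(x,2r))^{1/p},
\]
and so $\gamma(\{u>v\},x,r)\ge c\,(i^A\log(e/r))^{1-p}$. If $(p-1)\theta<1$, then
\[
\int_{4h_i}^1\gamma(\{u>v\},x,r)^\theta\,\frac{\mathrm dr}r\ge c\,i^{-A}\,e^{i(1-(p-1)\theta)}\to\infty\quad\text{as }i\to\infty .\qedhere
\]
\end{proof}

\section{Superposition and domination}\label{sec:dom}

A finite union of sets that are $\theta_p$-thin at $x$ is $\theta_p$-thin at $x$, and its complement accumulates at $x$. So the limits in Theorem~\ref{thm:main} are unique, and commute with sums and minima.

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
(i) The measures $\mu[w]$ and $\rho$ are comparable. Apply Theorem~\ref{thm:main} to the pairs $(u,w)$ and $(v,w)$. The two limits add up to $1$.

(ii) Let $\pi=\mu[\min\{u,v\}]$. In a ball $B\Subset\Omega$, take an $\cA$-superharmonic function $w$ with Riesz measure $\rho=\mu+\nu+\pi$. Theorem~\ref{thm:main}, with denominator $w$, gives
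\[
\frac{\mathrm d\pi}{\mathrm d\rho}=\min\Big\{\frac{\mathrm d\mu}{\mathrm d\rho},\frac{\mathrm d\nu}{\mathrm d\rho}\Big\}\quad\text{$\rho_s$-a.e.\ in }B.
\]
Multiplying by $\rho_s$ proves the claim.
\end{proof}

We need one consequence of Proposition~\ref{prop:known}(iii). Let $w$ be $\cA$-superharmonic. Let $\psi\in W^{1,G}(\Omega)$ be bounded, quasicontinuous and compactly supported, and let it vanish on $\{w\ge l\}$ for some $l$. Then
\begin{equation}\label{eq:test}
\int\cA(\nabla w)\cdot\nabla\psi=\int\psi\dd\mu_0[w].
\end{equation}
To see this, take $h=1$ on $(-\infty,l]$ and $h=0$ on $[l+1,\infty)$, and let $\varphi$ run through mollifications of $\psi$. These are uniformly bounded, and converge in $W^{1,G}$ and, along a subsequence, quasieverywhere.

The final testing argument in the next proof goes back to \cite{DMOP}.

\begin{proof}[Proof of Theorem~\ref{thm:dom}]
We replace $v$ by $v+\eps$, shrink $\Omega$, and add a constant to both functions. Thus we may assume that $\{u>v\}\Subset\Omega$ and $u,v\ge1$. Take $\varphi\in C_c^\infty(\Omega)$ with $\varphi=1$ on $\{u>v\}$, and put
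\[
H_k=\min\{(2-u/k)_+,1\},\qquad F_k=\{u>v\}\cap\{k<u<2k\},\qquad X=\cA(\nabla u)-\cA(\nabla v).
\]
For $w=u$ and for $w=\min\{u,v\}$, \eqref{eq:test} with $\psi=\varphi H_k$ gives
\[
\frac1k\int_{\{k<u<2k\}}\varphi\,\cA(\nabla w)\cdot\nabla u=\int H_k\cA(\nabla w)\cdot\nabla\varphi-\int\varphi H_k\dd\mu_0[w]\longrightarrow\int\varphi\dd\mu_s[w].
\]
By Corollary~\ref{cor:lattice}(ii), the two limits coincide. Subtracting, we get $k^{-1}\int_{F_k}X\cdot\nabla u\to0$.

We claim that also $k^{-1}\int_{F_k}(X\cdot\nabla u)_-\to0$. Use the notation of Section~\ref{sec:energy} with $u$ and $v$ interchanged, so that $t=v/u<1$ on $F_k$. For large $\Lambda$ and small $\eps>0$, split $F_k$ into three parts.
\begin{itemize}
\item Where $t\le1/\Lambda$, we have $v<2k/\Lambda$, and $(X\cdot\nabla u)_-\le CG(|\nabla v|)$ by Young's inequality. By \eqref{eq:trunc}, the contribution is at most $C/\Lambda$, with $C$ independent of $\Lambda$.
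\item Where $t>1/\Lambda$ and $z>\eps$, the contribution is at most $C\eps^{-2}\sigma_\Lambda(F_k)$. This tends to $0$ by Proposition~\ref{prop:energy}.
\item Where $t>1/\Lambda$ and $z\le\eps$, \eqref{eq:near} and $t<1$ give $(X\cdot\nabla u)_-\le C_\Lambda\big(\sqrt\eps+\omega(|\nabla u|/(2\Lambda))\big)G(|\nabla u|)$. By \eqref{eq:trunc} and $\omega(\infty)=0$, the contribution is at most $C_\Lambda\sqrt\eps+o(1)$.
\end{itemize}
Letting $k\to\infty$, then $\eps\to0$, and then $\Lambda\to\infty$ proves the claim. Hence $k^{-1}\int_{F_k}|X\cdot\nabla u|\to0$.

The function $\psi_k=\min\{(u-v)_+,1\}H_k$ is admissible in \eqref{eq:test} for both $u$ and $v$. Since $\mu_0\le\nu_0$ on $\{u>v\}$, we get $\int X\cdot\nabla\psi_k\le0$. Therefore
\[
\int_{\{0<u-v<1\}}H_k\,X\cdot(\nabla u-\nabla v)\le\frac1k\int_{F_k}|X\cdot\nabla u|\longrightarrow0 .
\]
By \eqref{eq:A1}, $\nabla u=\nabla v$ a.e.\ on $\{0<u-v<1\}$. Thus $|\nabla\psi_k|\le k^{-1}|\nabla u|\mathbf 1_{F_k}$, and $\int G(|\nabla\psi_k|)\le Ck^{1-p}$ by \eqref{eq:trunc}. Poincar\'e's inequality gives $\psi_k\to0$ in $L^1$, that is, $u\le v$ a.e.

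Finally, let $v(x)<\infty$. Then $d_j^v(x)\to0$, so by Lemma~\ref{lem:local}(b) we have $v\le v(x)+o(1)$ on half of $B_j(x)$. Hence $\lambda_j^u(x)\le v(x)+o(1)$, and $u(x)\le v(x)$.
\end{proof}

\end{document}
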